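\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=28mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\NN{\mathbb{N}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\EE{\mathbb{E}}
\def\GG{\mathcal{G}}
\def\FF{\mathcal{F}}
\def\XX{\mathcal{X}}
\def\LL{\mathcal{L}}
\def\KK{\mathcal{K}}
\def\HH{\mathcal{H}}
\def\BB{\mathfrak{B}}
\def\ee{\mathsf{e}}
\def\ii{\mathsf{i}}
\def\Cl{\mathrm{Cl}}
\def\Ind{\mathrm{Ind}}
\def\supp{\mathrm{supp}}
\def\hot{\mathbin{\hat{\otimes}}}

\begin{document}

\title[The Baum--Connes conjecture and negatively curved leaves]
{The Baum--Connes conjecture with coefficients for foliations with negatively curved leaves}
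\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lafforgue proved the Baum--Connes conjecture with commutative coefficients for the monodromy groupoid of a compact foliated manifold whose leaves are negatively curved. We prove it with coefficients in an arbitrary separable $C^*$-algebra. More generally, the conjecture with coefficients holds for every fibrewise hyperbolic Hausdorff \'etale groupoid, with no restriction on the topology of the unit space or on the transverse dynamics.
\end{abstract}

\maketitle
\parskip 4pt

\section{Introduction}

An operator which is elliptic along the leaves of a foliation is seldom Fredholm, but it has an index in the $K$-theory of the $C^*$-algebra of the foliation. The longitudinal index theorem of Connes and Skandalis \cite{CS84} describes this index topologically, and Baum and Connes \cite{BC00} conjectured a topological description of the whole $K$-theory group. In its general form, the conjecture concerns a locally compact groupoid $\GG$ and a separable $\GG$-$C^*$-algebra $A$. It predicts that the \emph{assembly map}
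\[
\mu_A: K^{\mathrm{top}}_*(\GG;A)\longrightarrow K_*(A\rtimes_r \GG)
\]
is bijective (see \cite{Tu00}). If this is true for every $A$, then $\GG$ is said to satisfy the \emph{Baum--Connes conjecture with coefficients}. Noncommutative coefficients are needed in several applications, for example to twisted $K$-theory and to the K\"unneth formula \cite{BP24, Mao26}.

Building on the work of Higson and Kasparov \cite{HK01}, Tu \cite{Tu99b} proved the conjecture with coefficients for amenable groupoids, and more generally for groupoids with the Haagerup property. Some hypothesis is necessary, by the counterexamples of Higson, Lafforgue and Skandalis \cite{HLS02}.

Negative curvature is a natural hypothesis which lies outside the scope of Tu's theorem, because it is compatible with property (T). Injectivity of the assembly map was proved by Kasparov and Skandalis \cite{KS03} for hyperbolic groups and by Tu \cite{Tu99a} for hyperbolic foliations. Surjectivity for hyperbolic groups with trivial coefficients is due to Lafforgue \cite{Laf02} and to Mineyev and Yu \cite{MY02}. In \cite{Laf07}, Lafforgue obtained the conjecture with \emph{commutative} coefficients in two cases: hyperbolic groups, and monodromy (or Poincar\'e) groupoids of compact foliated manifolds with negatively curved leaves. He later removed the commutativity assumption in the first case \cite{Laf12}. As far as we know, the second case has remained open. It does not reduce to the first, since a general foliation does not come from an action of a hyperbolic group.

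We settle the second case.

\begin{thm}\label{thm:foliation}
Let $(M,\FF)$ be a closed foliated manifold with a leafwise Riemannian metric of strictly negative sectional curvature, and let $\GG$ be its monodromy groupoid. Then
\[
\mu_A: K^{\mathrm{top}}_*(\GG;A)\longrightarrow K_*(A\rtimes_r \GG)
\]
is an isomorphism for every separable $\GG$-$C^*$-algebra $A$ and $*=0,1$.
\end{thm}

Only the large scale geometry of the leaves matters. We call an \'etale groupoid \emph{fibrewise hyperbolic} if it is cocompact and its range fibres are uniformly Gromov hyperbolic for a proper length function (Definition \ref{defn:hyperbolic}). Theorem \ref{thm:foliation} is a consequence of the next result.

\begin{thm}\label{thm:hyperbolic}
Every second countable, Hausdorff, fibrewise hyperbolic \'etale groupoid satisfies the Baum--Connes conjecture with coefficients.
\end{thm}

When the unit space is a point, this is the theorem of \cite{Laf12}, which we do not use. Theorem \ref{thm:hyperbolic} also applies to a holonomy groupoid, provided that it is Hausdorff and the holonomy covers of the leaves are uniformly hyperbolic. We make no claim about other holonomy groupoids.

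The proof has a geometric part and an analytic part. They are linked by the notion of \emph{almost invariant multipliers}, which are compactly supported functions whose translates are close to each other in the Schur multiplier norm (Definition \ref{defn:aim}). The geometric part constructs such functions on fibrewise hyperbolic groupoids. The analytic part is the following criterion.

\begin{thm}\label{thm:criterion}
Let $G$ be a second countable Hausdorff \'etale groupoid which is strongly amenable at infinity and has almost invariant multipliers. Then $G$ satisfies the Baum--Connes conjecture with coefficients.
\end{thm}

Here is an outline. Higson's convexity argument \cite{Hig00}, extended to \'etale groupoids by B\"onicke and Proietti \cite{BP24}, reduces Theorem \ref{thm:criterion} to the vanishing of $K_0(J_A\rtimes_r G)$ for an explicit algebra $J_A$ (Corollary \ref{cor:reduction}). We twist the coefficients by the Clifford algebra of the regular representation. For $J_A$, twisting is injective on $K$-theory (Proposition \ref{prop:injective}). For any coefficient algebra, almost invariant multipliers force it to be zero (Proposition \ref{prop:zero}). To construct the multipliers, we modify Ozawa's multipliers on hyperbolic graphs \cite{Oza08} by averaging the distance, in the spirit of \cite{MY02, Laf12}. We then average over random graphs on the fibres, which makes the result continuous in the transverse direction.

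Exterior algebras of regular representations and infinite-dimensional Clifford algebras are familiar from \cite{KS03, HK01}, and non-invariant Hilbert norms are central to \cite{Laf12}. In \cite{Laf12} these norms define a homotopy of representations with slow exponential growth. We use them only to locate the spectrum of one operator. They can therefore be chosen separately on each fibre, with no continuity and no equivariance, and this is what allows an arbitrary unit space.

Section \ref{sec:pre} contains the definitions and the results we quote, and Section \ref{sec:reduction} the reduction. The twisted algebras are introduced in Section \ref{sec:twisted}, and the index computation is carried out in Section \ref{sec:index}. Section \ref{sec:multipliers} constructs the multipliers, and Section \ref{sec:proof} completes the proofs of the three theorems. The estimates on hyperbolic graphs are proved in Appendix \ref{app}.

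\section{Preliminaries}\label{sec:pre}

Throughout, $G$ is a second countable, locally compact, Hausdorff \'etale groupoid with unit space $X$, range map $r$ and source map $s$. For $u\in X$ and $K\subseteq X$, put $G^u=r^{-1}(u)$ and $G|_K=r^{-1}(K)\cap s^{-1}(K)$. The $m$-fold fibre product of $G$ over $r$ is denoted by $G^{[m]}$, with $G^{[0]}=X$.

\subsection{Crossed products}

A \emph{$G$-algebra} is a $C_0(X)$-algebra $A$ with a continuous action $\alpha_g:A_{s(g)}\to A_{r(g)}$. Equivalently, the open bisections $U$ of $G$ act by compatible isomorphisms $\alpha_U: C_0(s(U))A\to C_0(r(U))A$ (see \cite{QS99}). We write $\otimes_X$ for the maximal balanced tensor product.

Let $A\rtimes_{\mathrm{alg}}G$ be the convolution algebra of compactly supported continuous sections of $r^*A$. Represent each fibre $A_u$ faithfully on a Hilbert space $H_u$. An element $a\in A\rtimes_{\mathrm{alg}}G$ acts on $\ell^2(G^u)\otimes H_u$ by the matrix
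\[
\lambda_u(a)_{x,y}=\alpha_x(a(x^{-1}y)),\qquad x,y\in G^u.
\]
The reduced crossed product $A\rtimes_r G$ is the completion for the norm $\sup_u\|\lambda_u(a)\|$.

\begin{lem}\label{lem:slow}
For every compact $L\subseteq G$ and $\varepsilon>0$, there is a proper continuous function $\psi:G\to[0,\infty)$ which vanishes on $L$ and satisfies $|\psi(gy)-\psi(y)|\le\varepsilon$ whenever $g\in L$ and $s(g)=r(y)$.
\end{lem}

\begin{proof}
We may assume that $L=L^{-1}$. Exhaust $G$ by compact sets $K_0\supseteq L,K_1,\dots$ such that $K_j\cup LK_j$ lies in the interior of $K_{j+1}$. Choose continuous $f_j:G\to[0,1]$ equal to $0$ on $K_j$ and to $1$ outside $K_{j+1}$. The function $\sum_j f_j$ vanishes on $K_0$ and takes values in $[j,j+1]$ on $K_{j+1}\setminus K_j$. Its values at $y$ and $gy$ therefore differ by at most $2$. Take $\psi=\frac{\varepsilon}{2}\sum_jf_j$.
\end{proof}

\subsection{Schur multipliers}

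For a kernel $\kappa:I\times J\to\CC$, the \emph{Schur norm} $\|\kappa\|_S$ is the least value of $\sup_i\|a_i\|\cdot\sup_j\|b_j\|$ over all factorisations $\kappa(i,j)=\langle a_i,b_j\rangle$ in Hilbert spaces. It is a norm, it is submultiplicative for pointwise products, and it equals the supremum of the Schur norms of the finite submatrices. It does not increase when rows or columns are deleted or repeated. See \cite[Appendix D]{BO08}.

\begin{defn}\label{defn:aim}
We say that $G$ has \emph{almost invariant multipliers} if for every compact $L\subseteq G$ and $\varepsilon>0$ there is a real function $\varphi\in C_c(G)$ such that:
\begin{enumerate}
\item $\varphi=1$ on $r(L)\cup s(L)$;
\item for every $u\in X$, the kernel
\[
\big((x,x'),y\big)\longmapsto \varphi(x^{-1}y)-\varphi(x'^{-1}y)
\]
on $\{(x,x')\in G^u\times G^u: x^{-1}x'\in L\}\times G^u$ has Schur norm at most $\varepsilon$.
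\end{enumerate}
\end{defn}

\subsection{Fibrewise hyperbolic groupoids}

A \emph{length function} is a map $\ell:G\to[0,\infty)$ which vanishes on $X$ and satisfies $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$. It defines the pseudometric $\ell(x^{-1}y)$ on each $G^u$. We do not require $\ell$ to be continuous.

\begin{defn}\label{defn:hyperbolic}
The groupoid $G$ is \emph{fibrewise hyperbolic} if there are a length function $\ell$, a compact set $K\subseteq X$ and a constant $c\geq1$ such that:
\begin{enumerate}
\item $\ell$ is bounded on compact sets, and $\{g\in G|_{K'}:\ell(g)\le R\}$ is relatively compact for every compact $K'\subseteq X$ and every $R$;
\item every point of $G^u$ is within distance $c$ of $G^u\cap s^{-1}(K)$;
\item every $G^u$ is $(c,c)$-quasi-isometric to a $c$-hyperbolic geodesic space.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:foliation}
Let $(M,\FF)$ be a closed foliated manifold with a leafwise Riemannian metric, and let $\GG$ be its monodromy or holonomy groupoid. Assume that $\GG$ is Hausdorff and that the corresponding covers $\GG^u$ of the leaves are hyperbolic with a common constant. Then $\GG$ is equivalent to a fibrewise hyperbolic \'etale groupoid.
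\end{lem}

\begin{proof}
Choose finitely many foliation charts $D\times T_i$, each relatively compact in a larger chart, and compact sets $K_i\subseteq T_i$ such that the sets $D\times K_i$ cover $M$. Let $T=\bigsqcup_iT_i$, mapped to $M$ through the centres of the plaques, and let $K=\bigsqcup_iK_i$. The pull-back $G$ of $\GG$ to $T$ is a second countable Hausdorff \'etale groupoid equivalent to $\GG$.

Let $\ell(g)$ be the infimum of the lengths of leafwise paths representing $g$. This function is locally bounded. A path of length at most $R$ is covered by a chain of plaques of bounded length, so the arrows with $\ell\le R$ form a relatively compact subset of $\GG$. Since $G|_{K'}\to\GG$ is proper for compact $K'$, condition (1) holds. The map $G^u\to\GG^u$ preserves distances. As the plaques have bounded diameter, the image of $G^u\cap s^{-1}(K)$ is a net in $\GG^u$, uniformly in $u$. This gives (2) and (3).
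\end{proof}

\subsection{Amenability at infinity}

The groupoid $G$ is \emph{strongly amenable at infinity} if it acts amenably on a locally compact space $Y$ whose anchor map $Y\to X$ is proper and has a continuous section $\sigma$. The space $Y$ can then be taken second countable. A \emph{tube} is a subset of $G^{[2]}$ whose image under $(x,y)\mapsto x^{-1}y$ is relatively compact.

\begin{prop}[{\cite[Sections 6 and 9]{AD}}]\label{prop:AD}
\leavevmode
\begin{enumerate}
\item $G$ is strongly amenable at infinity if and only if there is a net of continuous positive definite kernels on $G^{[2]}$, each supported in a tube and bounded by $1$ on the diagonal, which converges to $1$ uniformly on tubes.
\item In this case, the functor $A\mapsto A\rtimes_rG$ preserves short exact sequences.
\end{enumerate}
\end{prop}

Given $Y$ as above, let $Z$ be the space of probability measures on $Y$ which are supported in a single fibre. It is again an amenable $G$-space with a proper anchor map and a section, and its fibres are convex. The following combines Higson's argument \cite{Hig00} with Tu's theorem \cite{Tu99b}.

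\begin{prop}[{\cite[Proposition 4.7 and the proof of Theorem 4.8]{BP24}}]\label{prop:BP}
Let $G$ be strongly amenable at infinity and let $A$ be a separable $G$-algebra. Then $\iota:A\to A\otimes_XC_0(Z)$ induces an isomorphism on $K_*^{\mathrm{top}}(G;\cdot)$, and the assembly map for $A\otimes_XC_0(Z)$ is an isomorphism.
\end{prop}

\subsection{Index classes of non-self-adjoint operators}\label{ssec:index}

An odd element of a unital graded $C^*$-algebra is called \emph{gapped} if its spectrum does not meet $i\RR$. This holds if the spectrum of its square lies in the open right half-plane.

If $S$ is gapped, applying the function $\operatorname{sgn}\operatorname{Re}z$ to $S$ gives an odd element $J$ with $J^2=1$. Write $J=U|J|$. Then $J=J^{-1}=U^*(U|J|^{-1}U^*)$, so $U=U^*$ by uniqueness of the polar decomposition. Thus $U$ is an odd self-adjoint unitary which depends continuously on $S$.

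Let $E$ be a countably generated graded Hilbert module over a graded $C^*$-algebra $B$. An odd operator $S\in\LL(E)$ is \emph{essentially gapped} if it is gapped modulo $\KK(E)$. An odd self-adjoint lift of the resulting $U$ defines a Kasparov cycle, whose class we denote by
\[
\Ind(S)\in KK(\CC,B).
\]
This class is constant along norm continuous paths of essentially gapped operators. It is zero if $S$ is gapped in $\LL(E)$, since the cycle can then be chosen degenerate.

\section{Reduction}\label{sec:reduction}

In this section we reduce Theorem \ref{thm:criterion} to a vanishing statement. Let $G$ satisfy its hypotheses, and fix $Y$, $\sigma$ and $Z$ as above. By Proposition \ref{prop:BP} and the naturality of assembly, the composition of $\mu_A$ with
\begin{equation}\label{eq:iota}
\iota_*:K_*(A\rtimes_rG)\longrightarrow K_*\big((A\otimes_XC_0(Z))\rtimes_rG\big)
\end{equation}
is an isomorphism. So it is enough to show that \eqref{eq:iota} is injective.

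\begin{lem}\label{lem:compact}
It suffices to prove the injectivity of \eqref{eq:iota} when $X$ is compact.
\end{lem}

\begin{proof}
If $X$ is not compact, adjoin to $G$ a single unit $\infty$, so that the unit space of $G^+=G\cup\{\infty\}$ is the one-point compactification $X^+$. This is a second countable Hausdorff \'etale groupoid. It acts amenably on $Y^+$, and $\sigma$ extends continuously. A $G$-algebra is a $G^+$-algebra with zero fibre at $\infty$, and the map \eqref{eq:iota} is unchanged.

It remains to see that $G^+$ has almost invariant multipliers. For compact $L\subseteq G^+$, the set $L'=L\setminus X^+$ is compact in $G$. Take $\varphi$ for $L'$, and redefine it to be $1$ on the clopen set $X^+$. In Definition \ref{defn:aim}(2), the rows with $x^{-1}x'\in L'$ are unchanged, and the other rows are zero.
\end{proof}

From now until the end of Section \ref{sec:index}, we assume that $X$ is compact. Then $Y$ is compact and metrisable. Write $\|\nu\|$ for the total variation of a measure, and put
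\[
C=\{(u,\nu): u\in X,\ \nu\text{ is a positive measure on } Y_u,\ \|\nu\|\le1\}.
\]
With the weak-$*$ topology, $C$ is a compact metrisable $G$-space. It contains $Z$ as the closed invariant subset where $\|\nu\|=1$. We usually suppress $u$ from the notation. Define
\[
J_A=A\otimes_XC_0(C\setminus Z).
\]

\begin{cor}\label{cor:reduction}
Theorem \ref{thm:criterion} follows if, for $X$ compact, $K_0(J_A\rtimes_rG)=0$ for every separable $G$-algebra $A$.
\end{cor}

\begin{proof}
Replacing $A$ by its suspension, we also get $K_1(J_A\rtimes_rG)=0$. By Proposition \ref{prop:AD}(2), the restriction $A\otimes_XC(C)\to A\otimes_XC(Z)$ then induces an isomorphism on the $K$-theory of reduced crossed products. The map $A\to A\otimes_XC(C)$ is an equivariant homotopy equivalence, by scaling measures to zero. The composition of these two maps is $\iota$.
\end{proof}

\section{Twisted algebras}\label{sec:twisted}

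In this section we twist the coefficients by a Clifford algebra, and show that no $K$-theory is lost when the coefficient algebra is $J_A$.

\subsection{The Fock module}

Let $V$ be the $G$-equivariant Hilbert $C(X)$-module obtained by completing $C_c(G)$, with fibres $V_u=\ell^2(G^u)$. Then $V^{\otimes m}$ is the analogous completion of $C_c(G^{[m]})$. Bounded continuous functions on $G^{[m]}$ act on it by multiplication. Those which vanish at infinity act by compact operators, because $G^{[m]}\to X$ is a local homeomorphism. Symmetric functions preserve the direct summand $\Lambda^mV$.

The \emph{Fock module} is $F=\bigoplus_{m\ge0}\Lambda^mV$, graded by the parity of $m$. Up to signs, $F_u$ has an orthonormal basis indexed by the finite subsets $S\subseteq G^u$. For real $v\in C_c(G)$, let $\ee(v)$ be exterior multiplication by $v$, and let $\ii(v)=\ee(v)^*$ be contraction with $v$. Then
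\[
\ee(v)^2=\ii(v)^2=0,\qquad \ii(v)\ee(v')+\ee(v')\ii(v)=\langle v,v'\rangle.
\]

\begin{defn}
Let $\Cl\subseteq\LL(F)$ be the graded $G$-algebra generated by $C(X)$ and the odd elements $c(v)=\ee(v)+\ii(v)$. The \emph{twisted algebra} of a trivially graded $G$-algebra $A$ is $A\otimes_X\Cl$. The inclusion $j:A\to A\otimes_X\Cl$ induces
\[
j_*:K_0(A\rtimes_rG)\longrightarrow KK\big(\CC,(A\otimes_X\Cl)\rtimes_rG\big).
\]
\end{defn}

The fibre $\Cl_u$ is the Clifford $C^*$-algebra generated by the anticommuting odd self-adjoint unitaries $c_y=c(\delta_y)$, $y\in G^u$.

\subsection{Injectivity}

Our goal is the following statement, which does not use multipliers.

\begin{prop}\label{prop:injective}
For every separable $G$-algebra $A$, the map
\[
j_*:K_0(J_A\rtimes_rG)\longrightarrow KK\big(\CC,(J_A\otimes_X\Cl)\rtimes_rG\big)
\]
is injective.
\end{prop}

The idea is that a large finite subset of $G^u$ determines a point of $Z_u$, which hardly moves when one element is added, and that a point of $Z_u$ determines a contraction of the fibre of $J_A$.

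For $\nu,\nu'$ in the same fibre of $C$, put
\[
\nu\diamond\nu'=\nu+(1-\|\nu\|)\nu'.
\]
This operation is continuous and equivariant. We have $0\diamond\nu'=\nu'$, and $\nu\diamond\nu'\in Z$ as soon as $\nu$ or $\nu'$ lies in $Z$. Moreover $\|\nu_1\diamond\nu'-\nu_2\diamond\nu'\|\le2\|\nu_1-\nu_2\|$. By compactness, every $f\in C(C)$ is uniformly continuous for the total variation on the fibres of $C$.

Fix increasing compact sets $L_n$ whose interiors cover $G$. Let $\omega_n=e^{\psi_n}$, where $\psi_n$ is given by Lemma \ref{lem:slow} for $L_n$ and $1/n$. For $S=(y_1,\dots,y_m)\in G^{[m]}$, define
\[
\tilde\nu_n(S)=\frac1n\sum_{i=1}^m\omega_n(y_i)\,\delta_{y_i\sigma(s(y_i))},
\qquad
\nu_n(S)=\frac{\tilde\nu_n(S)}{\max(1,\|\tilde\nu_n(S)\|)}\in C.
\]
For $m\ge1$ and $\tau\in[0,1]$, also define
\[
\nu_n^\tau(S)=(1-\tau)\nu_n(S)+\tau\,\frac{\tilde\nu_n(S)}{\|\tilde\nu_n(S)\|}\in C.
\]
These are continuous symmetric functions of $S$.

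\begin{lem}\label{lem:measures}
\leavevmode
\begin{enumerate}
\item For fixed $n$, the measures $\nu_n(S)$ and $\nu_n^\tau(S)$ lie in $Z$ for all $S$ outside a compact subset of $\bigsqcup_mG^{[m]}$.
\item If $S'$ is obtained from $S$ by adding a point of $L_n$, then $\|\nu_n(S')-\nu_n(S)\|\le2/n$.
\item If $g\in L_n$, then $\|\nu_n(gS)-g\nu_n(S)\|\le2(e^{1/n}-1)$. The same holds for $\nu_n^\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\|\tilde\nu_n(S)\|<1$, then $m<n$ and $\omega_n(y_i)<n$ for all $i$. This proves (1). For positive measures $\nu,\nu'$ we have
\[
\Big\|\frac{\nu}{\max(1,\|\nu\|)}-\frac{\nu'}{\max(1,\|\nu'\|)}\Big\|\le\frac{2\|\nu-\nu'\|}{\max(1,\|\nu\|)}.
\]
For non-zero measures, the same inequality holds with the total masses as denominators. Now (2) follows from $\omega_n=1$ on $L_n$, and (3) follows from
$\|\tilde\nu_n(gS)-g\tilde\nu_n(S)\|\le(e^{1/n}-1)\|\tilde\nu_n(S)\|$.
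\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:injective}]
Let $D=\KK(F\otimes_{C(X)}J_A)$. It is a graded $G$-algebra on which $\Cl$ acts by multipliers. For $f\in C_0(C\setminus Z)$, consider the function
\[
(S,\nu')\longmapsto f(\nu_n(S)\diamond\nu').
\]
It vanishes for $\nu'\in Z$. By Lemma \ref{lem:measures}(1), it also vanishes for $S$ outside a compact set. Multiplication by this function is therefore a compact operator on $F\otimes_{C(X)}C_0(C\setminus Z)$. Tensoring with $A$, we obtain $C(X)$-linear $*$-homomorphisms
\[
\theta_n:J_A\longrightarrow D,
\]
whose images preserve each exterior degree.

In a fibre, $c_y$ is a signed permutation of the basis which adds or removes $y$. A function $v\in C_c(G)$ has support of uniformly bounded size in the fibres. Hence Lemma \ref{lem:measures}(2) gives $\|[\theta_n(b),c(v)]\|\to0$ for all $b\in J_A$. Thus $b\otimes c\mapsto(\theta_n(b)c)_n$ defines a graded $*$-homomorphism
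\[
\theta:J_A\otimes_X\Cl\longrightarrow\ell^\infty(\NN,D)/c_0(\NN,D).
\]
Let $\widetilde D\subseteq\ell^\infty(\NN,D)$ be the preimage of its range. By Lemma \ref{lem:measures}(3),
\[
\|\alpha_U(\theta_n(b))-\theta_n(\alpha_U(b))\|\longrightarrow0
\]
for every open bisection $U$ and every $b\in C_c(s(U))J_A$. So the termwise action of bisections makes $\widetilde D$ a separable $G$-algebra, and $\theta$ is equivariant.

Put $B=D\rtimes_rG$ and $\BB=\ell^\infty(\NN,B)/c_0(\NN,B)$. The coordinate maps give a homomorphism $\widetilde D\rtimes_rG\to\BB$ which vanishes on $c_0(\NN,D)\rtimes_rG$. By Proposition \ref{prop:AD}(2), $\theta$ therefore induces a graded $*$-homomorphism
\[
\Theta:(J_A\otimes_X\Cl)\rtimes_rG\longrightarrow\BB.
\]

The grading operator $\gamma$ of $F$ is $G$-invariant, so it is a multiplier of $\BB$ which implements the grading. It commutes with the range of $\Theta\circ j$. Let $\Theta^\pm=\frac{1\pm\gamma}{2}\,\Theta\circ j$. Push a Kasparov cycle forward by $\Theta$, and then remove the inner grading by the usual Morita equivalence. This can be done inside the separable subalgebra generated by the range of $\Theta$ and its product with $\gamma$. We get a homomorphism
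\[
KK\big(\CC,(J_A\otimes_X\Cl)\rtimes_rG\big)\longrightarrow K_0(\BB),
\]
where $\BB$ is now ungraded, whose composition with $j_*$ is $\Theta^+_*-\Theta^-_*$. We show that this difference is injective.

On $\Lambda^0V$ we have $\nu_n=0$. So the degree zero part of $\Theta\circ j$ is the corner inclusion $J_A\rtimes_rG\to B$, followed by the inclusion of $B$ in $\BB$ as constant sequences. Call this composition $\Theta^0$. On $\bigoplus_{m\ge1}\Lambda^mV$, replace $\nu_n$ by $\nu_n^\tau$. By Lemma \ref{lem:measures}(1) and (3), the construction above gives homomorphisms $J_A\rtimes_rG\to\BB$ for all $\tau$. They form a homotopy, since $\|\nu^\tau_n(S)-\nu^{\tau'}_n(S)\|\le|\tau-\tau'|$ for all $n$ and $S$. The homotopy commutes with $\gamma$, and it ends at zero because $\nu_n^1(S)\in Z$. Consequently
\[
\Theta^+_*-\Theta^-_*=\Theta^0_*.
\]

The corner $J_A\rtimes_rG$ is full in $B$, so its inclusion is an isomorphism on $K_0$. The map $K_0(B)\to K_0(\BB)$ is injective: lifting a partial isometry shows that two constant projections which are equivalent over the unitisation of $\BB$ are approximately equivalent, hence equivalent, over the unitisation of $B$. Thus $\Theta^0_*$ is injective, and so is $j_*$.
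\end{proof}

\section{The index computation}\label{sec:index}

We now bring in the multipliers and prove the following.

\begin{prop}\label{prop:zero}
Assume that $X$ is compact and $G$ has almost invariant multipliers. Then for every separable $G$-algebra $A$, the map
\[
j_*:K_0(A\rtimes_rG)\longrightarrow KK\big(\CC,(A\otimes_X\Cl)\rtimes_rG\big)
\]
is zero.
\end{prop}

Let $A^+=A+C(X)$ be the fibrewise unitisation. The extension $A\to A^+\to C(X)$ splits equivariantly, and split exactness is preserved by twisting, by reduced crossed products and by $KK$. So we may assume that $A$ is unital. After replacing $A$ by a matrix algebra over it, we have to show that $j_*[p]=0$ for a projection $p\in A\rtimes_rG$. Up to equivalence, $p$ is the spectral projection for $(\frac12,\infty)$ of a self-adjoint $a\in A\rtimes_{\mathrm{alg}}G$ whose spectrum lies within $\frac14$ of $\{0,1\}$. We fix such $a$ and $p$, and a compact set $L\supseteq X\cup\supp(a)$.

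\begin{lem}\label{lem:commutator}
There is a constant $C_p$ with the following property. Let $u\in X$, let $\HH$ be a Hilbert space, and let $(T_x)_{x\in G^u}$ be a bounded family of operators on $\HH$. Then the diagonal operator $T=\bigoplus_x1\otimes T_x$ on $\ell^2(G^u)\otimes H_u\otimes\HH$ satisfies
\[
\|[\lambda_u(p)\otimes1,T]\|\le C_p\sup_{x^{-1}x'\in L}\|T_x-T_{x'}\|.
\]
\end{lem}

\begin{proof}
Write $a=\sum_ia_i$ as a finite sum, with each $a_i$ supported in the intersection of $L$ with a bisection. The matrix $\lambda_u(a_i)$ has at most one non-zero entry in each row and column. This gives the inequality for $a$ in place of $p$, with constant $\sum_i\|a_i\|_\infty$. Now use Cauchy's formula for $p$ on the circle $|z-1|=\frac12$, where the resolvent of $a$ has norm at most $4$.
\end{proof}

For $n\in\NN$, let $F_{\le n}=\bigoplus_{m\le n}\Lambda^mV$. Consider the graded Hilbert modules
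\[
E_0=F_{\le n}\hot_{C(X)}(A\otimes_X\Cl),\qquad E=E_0\rtimes_rG.
\]
The second is a module over $(A\otimes_X\Cl)\rtimes_rG$. Both $A\rtimes_rG$ and $\LL(E_0)$ act on it, and $\KK(E_0)$ acts by compact operators. Choose faithful graded representations $H'_u$ of $\Cl_u$. Then $\LL(E)$ is faithfully represented on
\begin{equation}\label{eq:rep}
\bigoplus_{u\in X}\ell^2(G^u)\otimes H_u\otimes\big(\Lambda^{\le n}V_u\hot H'_u\big).
\end{equation}
Here $p$ acts by $\lambda_u(p)\otimes1$. An operator $T\in\LL(E_0)$ acts diagonally, and its entry $T_x$ at $x\in G^u$ is the translate by $x$ of the fibre of $T$ at $s(x)$.

Let $n_y=\ee(\delta_y)\ii(\delta_y)$ be the projection onto the basis vectors containing $y$. For a bounded continuous real function $f$ on $G$, define fibrewise
\[
N(f)=\sum_yf(y)\,n_y,\qquad Q(f)=\sum_yf(y)\,n_y\hot c_y.
\]
Up to sign, these operators are given in degree $m$ by the bounded continuous symmetric sections $\sum_if(y_i)$ and $\sum_if(y_i)c_{y_i}$ over $G^{[m]}$. They are thus self-adjoint elements of $\LL(E_0)$. Their entries at $x$ are $N(f_x)$ and $Q(f_x)$, where $f_x(y)=f(x^{-1}y)$. In particular $N=N(1)$ and $Q=Q(1)$ commute with $p$.

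The operators $N(f)$ commute with each other and with every $Q(f')$. Writing $\{\cdot,\cdot\}$ for the anticommutator, we also have
\begin{align}
\{Q(f),Q(f')\}&=2N(ff'),\label{eq:QQ}\\
\{\ee(v),Q(f)\}&=-\sum_yv(y)f(y)\,\ee(\delta_y)\hot c_y,\label{eq:eQ}\\
\{\ii(v),Q(f)\}&=\sum_yv(y)f(y)\,\ii(\delta_y)\hot c_y.\label{eq:iQ}
\end{align}
Since $Q^2=N$, the operator $pQ$ on $pE$ is zero in exterior degree $0$ and invertible on the complement. Hence
\begin{equation}\label{eq:indexQ}
\Ind(pQ)=j_*[p].
\end{equation}
We will connect $pQ$ to a gapped operator.

Choose $\varepsilon>0$ with $6C_p\sqrt\varepsilon\le\frac14$, and let $\varphi$ be given by Definition \ref{defn:aim} for $L$ and $\varepsilon$. Note that $\varphi=1$ on $X$. We regard $\varphi_x$ as a linear functional on $V_{r(x)}$.

\begin{lem}\label{lem:norm}
There are a constant $b\geq 1$ and Hilbert norms $|\cdot|_u$ on the spaces $V_u$ such that, for all $v\in V_u$ and all $x,x',y\in G^u$ with $x^{-1}x'\in L$,
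\[
\|v\|\le|v|_u\le 2b\|v\|,\qquad|\delta_y|_u\le2,\qquad|(\varphi_x-\varphi_{x'})(v)|\le2\varepsilon|v|_u.
\]
\end{lem}

\begin{proof}
As $\varphi$ has compact support, there is $b\ge1$ such that $\|\varphi_x-\varphi_{x'}\|_2\le\varepsilon b$ for all $x,x'$ in a common fibre. Fix $u$, and write $\varphi_x(y)-\varphi_{x'}(y)=\langle\eta_{x,x'},\xi_y\rangle$ with $\|\eta_{x,x'}\|\le\varepsilon$ and $\|\xi_y\|\le1$. For finitely supported $w$, let $\xi(w)=\sum_yw(y)\xi_y$, and put
\[
q(v)=\inf_w\big(\|\xi(w)\|^2+b^2\|v-w\|^2\big).
\]
This is the squared distance from $(0,bv)$ to a linear subspace of a Hilbert space, so it is a positive quadratic form. Clearly $q(v)\le b^2\|v\|^2$ and $q(\delta_y)\le1$. For every $w$ we have
\[
|(\varphi_x-\varphi_{x'})(v)|\le\varepsilon\|\xi(w)\|+\varepsilon b\|v-w\|,
\]
so the left side is at most $\varepsilon\sqrt{2q(v)}$. Set $|v|_u^2=q(v)+\|v\|^2$.
\end{proof}

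On the full Fock module, define
\[
T=\varepsilon^{-1/2}\,\ii(\varphi)+\varepsilon^{1/2}\,\ee(1_X),\qquad h=\max(1-N/n,0).
\]
Then $T^2=1$, and $T_x=\varepsilon^{-1/2}\ii(\varphi_x)+\varepsilon^{1/2}\ee(\delta_x)$. The operator $hTh$ preserves $F_{\le n}$, so we can form the odd operators
\[
D_n=hTh+n^{-1/2}Q\in\LL(E_0),\qquad S_n=pD_np\in\LL(pE).
\]

\begin{lem}\label{lem:gap}
For large $n$, the spectrum of $S_n^2$ lies in the open right half-plane.
\end{lem}

\begin{proof}
The spectrum can be computed on the range of $p$ in \eqref{eq:rep}. Give each $\Lambda V_u$ the Hilbert norm induced by $|\cdot|_u$. On $\Lambda^{\le n}V_u$ it is equivalent to the original norm, with constant $(2b)^n$ independent of $u$. So this change does not affect the spectrum. All norms in the rest of this proof are the new ones.

The operator $p$ is still an orthogonal projection, and $N$ and the operators $1\hot c_y$ are still self-adjoint. Exterior multiplication by $v$ has norm at most $|v|_u$, and contraction with a functional has norm at most the dual norm of that functional. By Lemma \ref{lem:norm},
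\[
\|T_x-T_{x'}\|\le\varepsilon^{-1/2}\cdot2\varepsilon+\varepsilon^{1/2}\cdot4=6\sqrt\varepsilon
\qquad(x^{-1}x'\in L).
\]
Since $\|h\|\le1$ and $Q$ commutes with $p$, Lemma \ref{lem:commutator} gives $\|[p,D_n]\|\le\frac14$.

Next, $h$ commutes with $Q$, so
\[
D_n^2=hTh^2Th+N/n+n^{-1/2}h\{T,Q\}h.
\]
The two summands of $T_x$ are bounded independently of $x$ and $n$, and they change the degree by one. Thus $\|[T,h^2]\|=O(1/n)$, and $hTh^2Th=h^4+O(1/n)$. By \eqref{eq:eQ} and \eqref{eq:iQ}, the operator $\{T_x,Q\}$ is a sum of a bounded number of uniformly bounded terms. Therefore
\[
D_n^2=g+O(n^{-1/2}),\qquad g=(1-N/n)^4+N/n.
\]
The operator $g$ is self-adjoint, commutes with $p$, and satisfies $g\ge\frac14$. Finally,
\[
S_n^2=pD_n^2p-pD_n(1-p)D_np,
\]
and the last term has norm at most $\|[p,D_n]\|^2\le\frac1{16}$. Hence $\|S_n^2-pg\|<\frac14$ for large $n$, which proves the lemma.
\end{proof}

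\begin{proof}[Proof of Proposition \ref{prop:zero}]
Fix $n$ as in Lemma \ref{lem:gap} and write $S=S_n$. From now on we use only the original $C^*$-norms. Since $S$ is gapped, $\Ind(S)=0$. By \eqref{eq:indexQ}, it remains to join $S$ to a positive multiple of $pQ$ through essentially gapped operators. Put $\Omega=2\|S\|+1$.

By Lemma \ref{lem:slow}, there are continuous functions $w_k:G\to[0,1]$ such that $w_k=0$ on $\supp(\varphi)$, the function $1-w_k$ has compact support, and $|w_k(gy)-w_k(y)|\le1/k$ for $g\in L$. Let $R_k=Q(w_k)$. From \eqref{eq:QQ} we get $\|Q(f)\|\le\sqrt n\,\|f\|_\infty$. So Lemma \ref{lem:commutator} gives
\begin{equation}\label{eq:R}
\|[p,R_k]\|\le C_p\sqrt n/k.
\end{equation}

\emph{First path: $S+t\,pR_kp$ for $0\le t\le\Omega$.}
As $X\subseteq\supp(\varphi)$, relations \eqref{eq:eQ} and \eqref{eq:iQ} show that $R_k$ anticommutes with $hTh$. Hence
\[
(D_n+tR_k)^2=D_n^2+P_{k,t},\qquad P_{k,t}=N(2tn^{-1/2}w_k+t^2w_k^2)\ge0.
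\]
The operator $P_{k,t}$ commutes with $D_n$, again because $w_k$ vanishes on $\supp(\varphi)$.

Work in the algebra of bounded sequences in $C([0,\Omega],\LL(E))$ modulo null sequences. Let $R$ and $P$ be the classes of $(tR_k)_k$ and $(P_{k,t})_k$. By \eqref{eq:R}, $R$ commutes with $p$, and hence so does $P=n^{-1/2}\{Q,R\}+R^2$. In the corner defined by $p$, we therefore have
\[
(S+pR)^2=S^2+pP,
\]
where $pP$ is positive and commutes with $S^2$. So the spectrum of this square lies in the open right half-plane. The spectrum of the class of a sequence contains all limit points of the spectra of its terms. It follows that for large $k$, the operator $S+t\,pR_kp$ is gapped for all $t\in[0,\Omega]$. Fix such a $k$ with $\|[p,R_k]\|\le\frac12$.

\emph{Second path: $tS+\Omega\,pR_kp$, with $t$ going from $1$ to $0$.}
The function $\sum_iw_k(y_i)^2$ is at least $1$ outside a compact subset of $\bigsqcup_{m\le n}G^{[m]}$. So $R_k^2=N(w_k^2)\ge1$ modulo compact operators, and therefore $(pR_kp)^2\ge\frac34p$ modulo compact operators. The self-adjoint operator $\Omega\,pR_kp$ thus has no essential spectrum in $(-\Omega/2,\Omega/2)$. Since $\|tS\|<\Omega/2$, the path is essentially gapped.

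\emph{Third path: $\Omega\,pQ\big((1-t)w_k+t\big)p$ for $0\le t\le1$.}
The function $(1-t)w_k+t$ dominates $w_k$, and the commutator of the corresponding operator with $p$ is $(1-t)[p,R_k]$. The preceding estimate shows that this path is essentially gapped as well. It ends at $\Omega\,pQ$.

We conclude that $j_*[p]=\Ind(pQ)=\Ind(S)=0$.
\end{proof}

\section{Multipliers on fibrewise hyperbolic groupoids}\label{sec:multipliers}

We no longer assume that $X$ is compact. This section verifies the hypotheses of Theorem \ref{thm:criterion}.

\begin{prop}\label{prop:geometry}
A fibrewise hyperbolic groupoid has almost invariant multipliers and is strongly amenable at infinity.
\end{prop}

We start from a statement about graphs. For positive integers $\delta,\Delta$, let $\XX(\delta,\Delta)$ be the class of connected $\delta$-hyperbolic graphs of degree at most $\Delta$. We identify a graph with its vertex set, write $d$ for the graph distance, and regard the closed balls $B(x,R)$ as induced subgraphs.

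\begin{prop}\label{prop:graphs}
Let $\delta,\Delta,\rho$ be positive integers and $\varepsilon>0$. There is $R>0$ with the following property. To each $\Gamma\in\XX(\delta,\Delta)$ and $x,y\in\Gamma$, one can assign a real number $\Phi_\Gamma(x,y)$ and a probability measure $\pi_\Gamma(x,y)$ on $B(x,R)$ such that:
\begin{enumerate}
\item both are preserved by isomorphisms between the marked balls
\[
\big(B(x,R+d(x,y)),\,x,\,y\big)
\]
of graphs in $\XX(\delta,\Delta)$;
\item $\Phi_\Gamma(x,x)=1$, and $\Phi_\Gamma(x,y)=0$ if $d(x,y)>R$;
\item the kernel $((x,x'),y)\mapsto\Phi_\Gamma(x,y)-\Phi_\Gamma(x',y)$, where $d(x,x')\le\rho$, has Schur norm at most $\varepsilon$;
\item $\|\pi_\Gamma(x,y)-\pi_\Gamma(x',y)\|_1\le\varepsilon$ if $d(x,x')\le\rho$.
\end{enumerate}
\end{prop}

The proof is in Appendix \ref{app}. When $X$ is not totally disconnected, the fibres $G^u$ need not carry invariant graph structures which vary continuously with $u$. They do carry random ones whose laws vary continuously.

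Let $\ell,K,c$ be as in Definition \ref{defn:hyperbolic}, and fix a compact set $L\subseteq G$. Enlarge $K$ so that it contains $r(L)\cup s(L)$. By conditions (2) and (3) of that definition, there is a constant $c'$ with the following property. Any $x,y\in G^u$ are joined by a chain of at most $c'\ell(x^{-1}y)+c'$ steps, each of length at most $c'$, whose intermediate points have source in $K$.

Choose $\chi\in C_c(X,[0,1])$ equal to $1$ on a neighbourhood of $K$. Choose $\eta\in C_c(G,[0,1])$, invariant under inversion and equal to $1$ on $\{g\in G|_{\supp(\chi)}:\ell(g)\le c'\}$. For $u\in X$, define a random graph $\Gamma^u$ by the following independent choices:
\begin{itemize}
\item each $x\in G^u$ is a vertex with probability $\chi(s(x))$;
\item each two-element set $\{x,y\}\subseteq G^u$ is open with probability $\eta(x^{-1}y)$.
\end{itemize}
The edges are the open pairs of vertices. Left multiplication by $g$ carries the law of $\Gamma^{s(g)}$ to the law of $\Gamma^{r(g)}$.

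\begin{lem}\label{lem:uniform}
There are $\delta,\Delta,\rho$ such that for every $u$, almost surely, $\Gamma^u\in\XX(\delta,\Delta)$ and any $x,x'\in G^u$ with $x^{-1}x'\in L$ are vertices at graph distance at most $\rho$.
\end{lem}

\begin{proof}
The degree is bounded because $\supp(\eta)$ is covered by finitely many bisections. Edges have bounded length because $\ell$ is bounded on $\supp(\eta)$. Almost surely, all points with source in $K$ are vertices, and distinct vertices $x,y$ with $\ell(x^{-1}y)\le c'$ are adjacent. By the choice of $c'$, the graph is connected and its inclusion in $G^u$ is a quasi-isometry with uniform constants. Hyperbolicity of geodesic spaces is invariant under quasi-isometry, with control of the constants \cite{GH90}. The last assertion holds because $\ell$ is bounded on $L$.
\end{proof}

\begin{lem}\label{lem:continuity}
Let $R'\in\NN$, and let $\Psi$ be a real function on the isomorphism classes of finite graphs with three marked vertices. Then
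\[
(x,y,z)\longmapsto\EE\,\Psi\big(B_{\Gamma^{r(x)}}(x,R'),x,y,z\big)
\]
is continuous on $G^{[3]}$. Here the random variable is taken to be zero unless $x$ is a vertex and $y,z$ lie in the ball.
\end{lem}

\begin{proof}
Let $(x,y,z)$ range over a compact neighbourhood of a point of $G^{[3]}$ lying over $u_0\in X$. Almost surely, the three points and the ball then lie in a fixed compact set $P\subseteq G$. Write $P\cap G^{u_0}=\{y_1,\dots,y_k\}$. Since $G$ is Hausdorff and \'etale, there are a neighbourhood $O$ of $u_0$ and disjoint open bisections $U_i\ni y_i$ with $r(U_i)=O$ and $P\cap r^{-1}(O)\subseteq\bigcup_iU_i$.

Let $y_i(u)$ be the point of $U_i\cap G^u$. Near the given triple, each of $x,y,z$ stays in a fixed $U_i$. The expectation is then a fixed polynomial in the continuous functions $\chi(s(y_i(u)))$ and $\eta(y_i(u)^{-1}y_j(u))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:geometry}]
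Given $L$ and $\varepsilon$, take $\delta,\Delta,\rho$ from Lemma \ref{lem:uniform} and apply Proposition \ref{prop:graphs}. Extend $\Phi$ and $\pi$ by zero when one of their arguments is not a vertex.

Define $\varphi(g)=\EE\,\Phi_{\Gamma^{r(g)}}(r(g),g)$. This function has compact support and equals $1$ on $K$. It is continuous by Proposition \ref{prop:graphs}(1) and Lemma \ref{lem:continuity}. Invariance of the laws gives
\[
\varphi(x^{-1}y)=\EE\,\Phi_{\Gamma^u}(x,y),\qquad x,y\in G^u.
\]
So every finite submatrix of the kernel in Definition \ref{defn:aim}(2) is an average of matrices of Schur norm at most $\varepsilon$. Hence $G$ has almost invariant multipliers.

For amenability at infinity we need base vertices. The interior of $s^{-1}(\chi^{-1}(1))$ meets every fibre $G^u$. By lifting a locally finite partition of unity on $X$ to bisections in this open set, we get a continuous $\beta:G\to[0,1]$ supported in it, such that $r$ is proper on $\supp(\beta)$ and $\sum_{o\in G^u}\beta(o)=1$ for all $u$. For $x,y\in G^u$, put
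\[
a(x,y)=\sum_{o\in G^u}\beta(o)\,\EE\big[\pi_{\Gamma^u}(x,o)(\{y\})\big].
\]
When $x$ ranges over a compact set, so do the points $o$ which contribute, and their graph distances from $x$ are bounded. Lemma \ref{lem:continuity} therefore shows that $a$ is continuous. It is supported in a tube, and $\sum_ya(x,y)=\chi(s(x))\le1$. If $x^{-1}x'\in L$, then $a(x,\cdot)$ and $a(x',\cdot)$ are probability vectors at $\ell^1$-distance at most $\varepsilon$.

It follows that $(x,x')\mapsto\sum_y\sqrt{a(x,y)a(x',y)}$ is a continuous positive definite kernel, supported in a tube and bounded by $1$. It differs from $1$ by at most $\varepsilon/2$ when $x^{-1}x'\in L$. Now apply Proposition \ref{prop:AD}(1).
\end{proof}

\section{Proofs of Theorems \ref{thm:foliation}, \ref{thm:hyperbolic} and \ref{thm:criterion}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By Corollary \ref{cor:reduction}, we may assume that $X$ is compact, and we must show that $K_0(J_A\rtimes_rG)=0$. On this group the map $j_*$ is injective by Proposition \ref{prop:injective}. It is zero by Proposition \ref{prop:zero}, applied to the separable $G$-algebra $J_A$.
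\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyperbolic}]
Combine Proposition \ref{prop:geometry} with Theorem \ref{thm:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:foliation}]
Since $M$ is compact, the leaves are complete and their curvature is at most $-\kappa$ for some $\kappa>0$. Their universal covers are $\mathrm{CAT}(-\kappa)$, and so are uniformly hyperbolic. By the Cartan--Hadamard theorem, the leafwise exponential map $T\FF\to\GG$ is a bijective local homeomorphism. In particular $\GG$ is Hausdorff. By Lemma \ref{lem:foliation}, it is equivalent to a fibrewise hyperbolic \'etale groupoid. The Baum--Connes conjecture with coefficients is invariant under equivalence of groupoids (see \cite{LeG99, Tu00}), so Theorem \ref{thm:hyperbolic} applies.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:graphs}}\label{app}

Write $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$. After enlarging the integer $\delta$, we may assume that in every graph of $\XX=\XX(\delta,\Delta)$ the geodesic triangles are $\delta$-thin in the tripod sense, and that
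\begin{equation}\label{eq:fourpoint}
(x|y)_w\ge\min\{(x|z)_w,(z|y)_w\}-\delta.
\end{equation}
In particular, $(x|y)_w\le d(w,[x,y])\le(x|y)_w+\delta$ for every geodesic $[x,y]$. See \cite{GH90}. The letter $C$ denotes constants which depend only on $\delta,\Delta,\rho$.

\begin{thm}[{Ozawa \cite[Theorem 1]{Oza08}}]\label{thm:ozawa}
For every $\Gamma\in\XX$, $t>0$ and integer $k\ge0$,
\[
\|e^{-td}\|_S\le C\qquad\text{and}\qquad\|1_{\{d=k\}}\|_S\le C(k+1).
\]
\end{thm}

Ozawa states this for a single graph. The constant is uniform on $\XX$, because any sequence of graphs in $\XX$ embeds isometrically in one hyperbolic graph of bounded degree: join them by single edges to the successive vertices of a ray.

The kernels $e^{-td}$ are not quite what we need, since $d(x',y)-d(x,y)$ can depend on fine details of the position of $y$, however far away $y$ is. We will correct $d$ by a bounded term which makes this dependence small. Put
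\[
b_{x,y}(v)=d(v,y)-d(x,y),\qquad e_{x,y}(v)=d(x,v)+b_{x,y}(v)\ge0.
\]
The first lemma adapts the usual proof of property A for hyperbolic graphs (see \cite[Section 5.3]{BO08}).

\begin{lem}\label{lem:m}
For $\varepsilon_0>0$, there are an integer $R_0\geq\rho$ and probability measures $m(x,y)$ on $B(x,R_0)$, defined for $\Gamma\in\XX$ and $d(x,y)\ge R_0$, such that:
\begin{enumerate}
\item $m(x,y)$ is determined, compatibly with isomorphisms, by the rooted ball $B(x,3R_0)$ and the restriction of $b_{x,y}$ to $B(x,R_0)$;
\item $e_{x,y}\le4\delta$ on the support of $m(x,y)$;
\item if $d(x,x')\le\rho$ and $(y|y')_x\ge2R_0$, then $\|m(x,y)-m(x',y')\|_1\le\varepsilon_0$, and $e_{x',y'}\le4\delta$ on the support of $m(x,y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R_0=4n$ with $n$ large. Let $\Sigma(x,y)$ be the non-empty set of vertices $v$ with $d(x,v)=4n$ and $e_{x,y}(v)=0$. In the situation of (3), thinness of the triangles $xyy'$ and $xx'y'$ shows that $\Sigma(x,y)\cup\Sigma(x',y')$ has diameter at most an integer $c_0\geq\rho$ which depends only on $\delta$ and $\rho$.

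For integers $0\le j\le n/4$, let $A_j(x,y)$ be the set of vertices $v$ such that $n-j\le d(x,v)\le2n+j$ and $v$ lies on a geodesic from $B(x,j)$ to the $j$-neighbourhood of $\Sigma(x,y)$. These sets increase with $j$, and $|A_0(x,y)|\ge n$.

Suppose that $v\in A_j(x,y)$ lies on $[x_1,z_1]$, where $d(x,x_1)\le j$ and $d(z,z_1)\le j$ for some $z\in\Sigma(x,y)$. Then $v$ is within $2\delta$ of $[x_1,x]\cup[x,z]\cup[z,z_1]$. Its distance from the first and last of these segments is at least $n/2>2\delta$. So $v$ is within $2\delta$ of $[x,z]$, which extends to a geodesic from $x$ to $y$. Thus $e_{x,y}\le4\delta$ on $A_j(x,y)$. As all geodesics from $x$ to $y$ are $\delta$-close, we also get $|A_j(x,y)|\le Cn$.

Put $J=\lfloor n/4\rfloor-c_0$ and $H(x,y)=\sum_{j=0}^J1_{A_j(x,y)}$. Let $m(x,y)$ be the normalisation of $H(x,y)$. Then (1) and (2) hold. In the situation of (3), we have $A_j(x,y)\subseteq A_{j+c_0}(x',y')$ for $j\le J$, and the same with the two pairs exchanged. This gives the assertion about the support. It also gives
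\[
H(x,y)\le H(x',y')+c_0\,1_{A_{J+c_0}(x',y')}
\]
and the symmetric inequality. So $\|H(x,y)-H(x',y')\|_1\le Cn$, whereas $\|H(x,y)\|_1\ge(J+1)n$. Hence (3) holds for large $n$.
\end{proof}

For a vertex $w$ and $k\in\NN$, we call the restriction of $b_{w,y}$ to $B(w,k)$ the \emph{$k$-type of $y$ at $w$}. The number of $k$-types at $w$ is bounded in terms of $k$ and $\Delta$.

\begin{lem}\label{lem:type}
Suppose that $y$ and $y'$ have the same $6\delta$-type at $w$, and that $(z|y)_w\le3\delta$. Then
\[
d(z,y')-d(z,y)=d(w,y')-d(w,y).
\]
\end{lem}

\begin{proof}
If $d(w,y)<6\delta$, then no neighbour of $y$ is closer to $y'$ than $y$ is, so $y'=y$. Otherwise, the point of $[w,y]$ at distance $6\delta$ from $w$ also lies on a geodesic from $w$ to $y'$. Thus $(y|y')_w\ge6\delta$, and \eqref{eq:fourpoint} forces $(z|y')_w\le4\delta$. Both $[z,y]$ and $[z,y']$ therefore contain a vertex of $B(w,6\delta)$. Hence
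\[
d(z,y)-d(w,y)=\min_{v\in B(w,6\delta)}\big(d(z,v)+b_{w,y}(v)\big),
\]
and likewise for $y'$. The two minima are equal.
\end{proof}

\begin{lem}\label{lem:schur}
Let $\Gamma\in\XX$, let $I$ be a set with a map $i\mapsto x_i\in\Gamma$, and let $\kappa:I\times\Gamma\to\RR$ satisfy $|\kappa|\le1$. Suppose that for some $R_1\in\NN$ and $\theta\ge0$:
\begin{enumerate}
\item for each $i$, the value $\kappa(i,y)$ depends only on the $R_1$-type of $y$ at $x_i$;
\item $|\kappa(i,y)-\kappa(i,y')|\le\theta$ whenever $(y|y')_{x_i}\ge R_1$.
\end{enumerate}
Then for $0<t\le1$,
\[
\big\|\kappa(i,y)e^{-td(x_i,y)}\big\|_S\le C\theta\,t^{-1}+C'\,t^{-1/2},
\]
where $C'$ depends only on $\delta,\Delta,R_1$.
\end{lem}

\begin{proof}
Fix a vertex $o$, and for each vertex $x$ a geodesic $\gamma_x$ from $x$ to $o$. By Theorem \ref{thm:ozawa}, the kernel $\kappa(i,o)e^{-td(x_i,y)}$ has Schur norm at most $C$. It remains to treat $\kappa'(i,y)=\kappa(i,y)-\kappa(i,o)$.

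Fix $i$, and write $x=x_i$. For $0\le k\le d(x,o)$, put $w=\gamma_x(k)$ and
\[
f_{i,k}(y)=
\begin{cases}
\kappa'(i,y)\,e^{2t(x|y)_w}&\text{if }\lfloor(y|o)_x\rfloor=k,\\
0&\text{otherwise.}
\end{cases}
\]
Since $d(x,y)=k+d(w,y)-2(x|y)_w$, we have
\begin{equation}\label{eq:decomposition}
\kappa'(i,y)e^{-td(x,y)}=\sum_ke^{-tk}f_{i,k}(y)\,e^{-td(\gamma_x(k),y)}.
\end{equation}

Suppose that $\lfloor(y|o)_x\rfloor=k$. Then $w$ is within $2\delta$ of both $[x,y]$ and $\gamma_y$, so $(x|y)_w\le2\delta$ and $(o|y)_w\le2\delta$. Let $y'$ have the same $6\delta$-type at $w$ as $y$. Lemma \ref{lem:type} for $z=x$ and $z=o$ gives
\[
(y'|o)_x=(y|o)_x\qquad\text{and}\qquad(x|y')_w=(x|y)_w.
\]

Put $k_0=R_1+4\delta$, and assume first that $k\ge k_0$. For $z\in B(x,R_1)$ we have $(x|z)_w\ge4\delta$, so $(z|y)_w\le3\delta$ by \eqref{eq:fourpoint}. By Lemma \ref{lem:type}, the vertices $y$ and $y'$ have the same $R_1$-type at $x$. We have shown that, for $k\geq k_0$, the function $f_{i,k}$ depends only on the $6\delta$-type at $\gamma_x(k)$. By (2), it is bounded by $e^{4\delta}\theta$.

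Let $\tau_w(y)$ denote the $6\delta$-type of $y$ at $w$. In the $\ell^2$-space on the pairs $(w,\tau)$, where $\tau$ is a $6\delta$-type at $w$, define
\[
\xi_i=\sum_{k\ge k_0}\sum_\tau e^{-tk}f_{i,k}(\tau)\,\delta_{(\gamma_{x_i}(k),\tau)},
\qquad
\zeta_y=\sum_{w:\,d(w,\gamma_y)\le2\delta}e^{-td(w,y)}\,\delta_{(w,\tau_w(y))}.
\]
If $f_{i,k}(y)\neq0$, then $\gamma_{x_i}(k)$ is within $2\delta$ of $\gamma_y$. So $\langle\xi_i,\zeta_y\rangle$ is exactly the part of \eqref{eq:decomposition} with $k\ge k_0$. Summing geometric series gives $\|\xi_i\|\le C\theta t^{-1/2}$ and $\|\zeta_y\|\le Ct^{-1/2}$. This part therefore has Schur norm at most $C\theta/t$.

For $k<k_0$, the ball $B(w,6\delta+R_1+k_0)$ contains both $B(w,6\delta)$ and $B(x,R_1)$. So $f_{i,k}$ depends only on the $(6\delta+R_1+k_0)$-type at $w$, and it is bounded by $2e^{4\delta}$. Use the same factorisation with these finer types. The vector $\xi_i$ now has a number of terms bounded in terms of $\delta,\Delta,R_1$, while still $\|\zeta_y\|\le Ct^{-1/2}$. This part has Schur norm at most $C't^{-1/2}$.
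\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:graphs}]
Let $\varepsilon_0>0$ be small, and take $R_0$ and $m$ from Lemma \ref{lem:m}. Define
\[
\tilde d(x,y)=d(x,y)+\beta(x,y),\qquad
\beta(x,y)=
\begin{cases}
\int e_{x,y}\,dm(x,y)&\text{if }d(x,y)\ge R_0,\\
0&\text{otherwise.}
\end{cases}
\]
Then $0\le\beta\le4\delta$. For fixed $x$, the value $\beta(x,y)$ depends only on the $R_0$-type of $y$ at $x$. Note here that $d(x,y)\ge R_0$ if and only if this type takes the value $-R_0$.

For $i=(x,x')$ with $d(x,x')\le\rho$, put $x_i=x$ and
\[
D(i,y)=\tilde d(x',y)-\tilde d(x,y).
\]
We have $|D|\le\rho+4\delta$, and $D(i,y)$ depends only on $i$ and the $2R_0$-type of $y$ at $x$. We claim that
\begin{equation}\label{eq:oscillation}
|D(i,y)-D(i,y')|\le16\delta\varepsilon_0\qquad\text{if }(y|y')_x\ge2R_0.
\end{equation}
Indeed, let $x''\in\{x,x'\}$ and $y''\in\{y,y'\}$. By Lemma \ref{lem:m}(2) and (3), replacing $m(x'',y'')$ by $m(x,y)$ in the definition of $\beta(x'',y'')$ changes it by at most $4\delta\varepsilon_0$. That is,
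\[
\Big|\tilde d(x'',y'')-\int\big(d(x'',v)+d(v,y'')\big)\,dm(x,y)(v)\Big|\le4\delta\varepsilon_0.
\]
The alternating sum of these four integrals vanishes, which proves \eqref{eq:oscillation}.

For $0<t\le1$, write
\[
e^{-t\tilde d(x,y)}-e^{-t\tilde d(x',y)}=t\,\kappa_t(i,y)\,e^{-td(x,y)},
\qquad\kappa_t=\frac{1-e^{-tD}}{t}.
\]
The kernel $\kappa_t$ is bounded by $C$ and is a $C$-Lipschitz function of $D$. Apply Lemma \ref{lem:schur} to a fixed multiple of it, with $R_1=2R_0$. By \eqref{eq:oscillation}, the left side has Schur norm at most
\[
C\varepsilon_0+CC'\sqrt t.
\]
We first choose $\varepsilon_0\le\varepsilon/3$, which fixes $R_0$ and $C'$, and then $t$, so that this is at most $\varepsilon/2$.

Set $\Phi_\Gamma=e^{-t\tilde d}\,1_{\{d\le R\}}$. The error caused by the truncation is
\[
e^{-t\tilde d}-\Phi_\Gamma=\big(e^{-t\beta}e^{-td/2}\big)\cdot\sum_{k>R}e^{-tk/2}\,1_{\{d=k\}}.
\]
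By Lemma \ref{lem:schur} with $\theta=1$, the first factor has Schur norm bounded uniformly on $\XX$. By Theorem \ref{thm:ozawa}, the Schur norm of the second tends to zero uniformly as $R\to\infty$. For large $R$ the error has Schur norm at most $\varepsilon/4$, and (2) and (3) follow.

Finally, let $\vartheta:\RR\to[0,1]$ be equal to $0$ up to $3R_0$, equal to $1$ from $3R_0+\rho/\varepsilon_0$ on, and affine in between. Put
\[
\pi_\Gamma(x,y)=\big(1-\vartheta(d(x,y))\big)\delta_y+\vartheta(d(x,y))\,m(x,y),
\]
and enlarge $R$ so that $R\ge3R_0+\rho/\varepsilon_0$. Then $\pi_\Gamma(x,y)$ is supported in $B(x,R)$. If $d(x,x')\le\rho$, the two values of $\vartheta$ differ by at most $\varepsilon_0$. If one of them is non-zero, then $d(x,y)\ge2R_0$, and Lemma \ref{lem:m}(3) applies with $y'=y$. Hence $\|\pi_\Gamma(x,y)-\pi_\Gamma(x',y)\|_1\le3\varepsilon_0$, which gives (4).

A geodesic from $B(x,R_0)$ to $y$ stays in $B(x,R_0+d(x,y))$. So the marked ball in (1) determines the $R_0$-type of $y$ at $x$, and (1) follows from Lemma \ref{lem:m}(1).
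\end{proof}

\end{document}
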